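\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dol}{\mathcal M_{\mathrm{Dol}}}
\newcommand{\dR}{\mathcal M_{\mathrm{dR}}}
\newcommand{\NAH}{\mathrm{NAH}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Non-abelian Hodge theory at complex coupling and the conformal limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
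We solve Hitchin's equation with a complex coupling constant $t$, for every stable Higgs bundle of rank $n$ on a closed Riemann surface and every $t$ with $|\arg t|<\pi/n$. For $|\arg t|<\pi/(2n-1)$, the resulting flat connections give a homeomorphism between the Dolbeault and de Rham moduli spaces, which is a diffeomorphism on the stable locus. Both angles are optimal. These are Hitchin--Simpson and Donaldson--Corlette theorems for complex harmonic bundles.

At the vertex $t=0$, we prove that Gaiotto's conformal limit exists for every polystable Higgs bundle and gives a bijection between the two moduli spaces.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{A complex coupling constant}
Let $X$ be a closed Riemann surface of genus $\mathtt g\ge2$ with canonical bundle $\mathcal K$, and let $n\ge2$. All Higgs bundles have degree zero. We write $\Dol$ and $\dR$ for the moduli spaces of polystable Higgs bundles and of semisimple flat bundles of rank $n$.

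Hitchin's equation on a Higgs bundle $(E,\db_E,\phi)$ makes sense for any non-degenerate sesquilinear form $h$, Hermitian or not. In a holomorphic frame, write $h(u,v)=v^*hu$ and set
\[
\partial_h=\partial+h^{-1}\partial h,\qquad F_h=\db(h^{-1}\partial h),\qquad \phi^h=h^{-1}\phi^*h.
\]
For $t\in\C^*$, the equation
\begin{equation}\label{eq:H}
F_h+t[\phi,\phi^h]=0
\end{equation}
says that the connection $D_t=\db_E+\partial_h+\phi+t\phi^h$ is flat. Three regimes are well known.
\begin{itemize}
\item For $t>0$, Hermitian solutions were found by Hitchin and Simpson \cite{Hi,Si88}. With the theorem of Donaldson and Corlette \cite{Do,Co}, the case $t=1$ is the non-abelian Hodge correspondence. On the rank $2$ Hitchin section it is the Hitchin--Wolf parametrization of Teichm\"uller space \cite{Hi,Wo}.
\item The limit $t\to0^+$ is Gaiotto's conformal limit \cite{Ga}. On the rank $2$ Hitchin section it is the Schwarzian parametrization of projective structures.
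\item For $t^2<0$, on the same section, \eqref{eq:H} is the Gauss equation for minimal surfaces in $\mathbb H^3$ studied by Uhlenbeck \cite{Uh}.
\end{itemize}
El Emam and Sagman \cite{ES2} showed that these three rank $2$ constructions are restrictions of one holomorphic map. Their tool is the theory of complex harmonic maps and bundles from \cite{ES1}; see also \cite{EMRST}. In these works, solutions are obtained by perturbing real or explicit ones and by applying a $\C^*$-action. This leaves open whether complex harmonic bundles satisfy global existence and uniqueness theorems like those of the real theory. We prove such theorems for \eqref{eq:H}, in every rank.

Call $h$ \textbf{accretive} if $\re h(v,v)>0$ for all $v\ne0$. At each point there is then a basis in which $h=\diag(e^{i\beta_1},\dots,e^{i\beta_n})$, with \textbf{phases} $\frac\pi2>\beta_1\ge\dots\ge\beta_n>-\frac\pi2$. Fix a flat Hermitian metric on $\det E$. We say that $h$ is \textbf{normalized} if it induces this metric and $\sum\beta_j=0$. A normalized accretive form is \textbf{sectorial} if at every point
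\[
\kappa(h):=\max_{1\le\ell<n}\frac{2(\beta_1+\dots+\beta_\ell)}{\ell(n-\ell)}<\frac\pi n.
\]
Let $\Sigma=\{t\in\C^*:|\arg t|<\pi/n\}$.

\begin{thm}\label{thm:A}
Let $(E,\db_E,\phi)$ be a stable Higgs bundle of rank $n$. For every $t\in\Sigma$, equation \eqref{eq:H} has exactly one smooth sectorial solution $h_t$. Moreover:
\begin{enumerate}
\item $h_t$ depends holomorphically on $t$, and $\kappa(h_t)\le|\arg t|$;
\item the linearization of \eqref{eq:H} at $h_t$ is invertible on trace-free endomorphisms.
\end{enumerate}
For every $X$ and $n$, there are stable Higgs bundles for which $h_t$ has no holomorphic continuation, through smooth non-degenerate forms, to a sector $|\arg t|<\theta_0$ with $\theta_0>\pi/n$.
\end{thm}

For $n=2$ the sector is a half-plane, and Uhlenbeck's equation lies on its edge.

Suppose that $\phi$ is symmetric for a holomorphic orthogonal structure $Q$, as on the Hitchin section. For $t>0$, the connection $\db_E+\partial_{h_t}$ preserves $Q$ and $\phi^{h_t}$ is $Q$-symmetric. Both properties persist on $\Sigma$ by analytic continuation. By the dictionary in \cite[Section 5.1]{ES2}, we obtain the following.

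\begin{cor}
Let $(E,\db_E,\phi,Q)$ be an $\mathrm{SL}(n,\R)$-Higgs bundle whose underlying Higgs bundle is stable. Whenever $t=ab\in\Sigma$, the tuple $(E,Q,\db_E+\partial_{h_t},a\phi,b\phi^{h_t})$ is a complex harmonic bundle. It defines an equivariant complex harmonic map $\widetilde X\to\mathrm{SL}(n,\C)/\mathrm{SO}(n,\C)$.
\end{cor}

\subsection{A holomorphic family of correspondences}
For a polystable Higgs bundle, define $h_t$ by summing over stable summands, with flat metrics on those of rank one. The connection $D_t$ does not depend on the choices, since this holds for $t>0$. Let $\NAH_t\colon\Dol\to\dR$ send a Higgs bundle to the class of $D_t$.

\begin{thm}\label{thm:B}
Suppose that $|\arg t|<\pi/(2n-1)$. Then $D_t$ is semisimple, and it is irreducible if and only if the Higgs bundle is stable. The map
\[
\NAH_t\colon\Dol\to\dR
\]
is a homeomorphism, and a diffeomorphism from the stable locus onto the irreducible locus. For $t=e^{i\pi/(2n-1)}$, its differential at the Fuchsian point is singular.
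\end{thm}

\begin{remark}
General complex harmonic bundles involve two complex structures and two independent Higgs fields. Here there is one complex structure, and both fields come from one Higgs bundle, which may be arbitrarily large. We make no claim about arbitrary pairs.
\end{remark}

\subsection{The conformal limit}
Gaiotto \cite{Ga} conjectured that, on the Hitchin section, $D_t$ converges to an oper as $t\to0^+$. This was proved in \cite{DFKMMN}. Collier and Wentworth \cite{CW} proved convergence whenever $\lim_{R\to0}[(E,R\phi)]\in\Dol$ is stable. They also showed that the conformal limit identifies the attracting sets of such a point in $\Dol$ and $\dR$. For strictly polystable limit points, Kwong \cite{Kw} proved convergence on a sublocus of the attracting set, assuming that the limit point has zero Higgs field or abelian automorphism group. We remove all of these hypotheses.

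\begin{thm}\label{thm:C}
For every polystable Higgs bundle there is an integer $N\ge1$ such that, for small $t>0$, the connection $D_t$ is a power series in $t^{1/N}$ converging in $C^\infty$. In particular the conformal limit $D_0=\lim_{t\to0^+}D_t$ exists.

The assignment $(E,\db_E,\phi)\mapsto(E,D_0)$, acting as the identity on morphisms, is a tensor equivalence from polystable Higgs bundles to semisimple flat bundles. It induces a bijection $\NAH_0\colon\Dol\to\dR$.
\end{thm}

No gauge transformations are applied in taking the limit. The $\hbar$-conformal limit is obtained by replacing $\phi$ with $\hbar^{-1}\phi$, so the theorem covers every $\hbar\in\C^*$.

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects linear algebra and the classical results that we use. In Section \ref{sec:exist} we prove Theorem \ref{thm:A}. We approximate Donaldson's heat flow by a product, in the style of Trotter and Chernoff, of two holomorphic operations that preserve sectorial forms. Vitali's theorem then carries convergence from real $t$ to complex $t$. In Section \ref{sec:corr} we deduce Theorem \ref{thm:B} from a Chern--Weil inequality. In Section \ref{sec:CL} we prove Theorem \ref{thm:C}. The main step is to make harmonic metrics real analytic along a degenerating arc, by an induction modeled on Kirwan's partial desingularization \cite{Ki}.

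\section{Preliminaries}\label{sec:prelim}

\subsection{Accretive forms}
The phases of an accretive matrix are classical; see \cite{WCKQ}. The basis diagonalizing $h$ is orthonormal for a Hermitian metric $|h|$, and $h=|h|e^{iB}$ with $e^{2iB}=(h^*)^{-1}h$. Both $|h|$ and $B$ depend smoothly on $h$, and $\re h=\frac12(h+h^*)=|h|\cos B$.

The Cayley transform identifies accretive matrices with the open unit ball of matrices. We write $d$ for the Kobayashi distance of this domain. It is complete, locally comparable to any norm, and independent of the basis.

For a linear map $A\colon(E_1,h_1)\to(E_2,h_2)$, put $A^h=h_1^{-1}A^*h_2$. Then $h_1(A^hu,v)=h_2(u,Av)$, and in diagonalizing bases
\begin{equation}\label{eq:trace}
\tr(AA^h)=\sum_{i,j}|A_{ij}|^2e^{i(\beta_i(h_2)-\beta_j(h_1))}.
\end{equation}
Similarly, $\partial_h$ is characterized by $\partial(h(u,v))=h(\partial_hu,v)+h(u,\db_Ev)$.

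Write $\psi_\ell=\beta_1+\dots+\beta_\ell$, $r_\ell=\ell(n-\ell)/2$ and $\beta_{ij}=\beta_i-\beta_j$.

\begin{lem}\label{lem:gap}
Let $h$ be sectorial and $\kappa=\kappa(h)$. Then $|\beta_j|\le(n-1)\kappa/2$ for all $j$. If $\kappa>0$ and $\psi_\ell=\kappa r_\ell$, then
\[
\kappa\le\beta_{ij}\le(n-1)\kappa\qquad\text{for }i\le\ell<j.
\]
In this case $\psi_\ell$ is smooth near $h$, and $\dot\psi_\ell=\im\tr(\Pi h^{-1}\dot h)$, where $\Pi$ is the spectral projection of $B$ for $\beta_1,\dots,\beta_\ell$.
\end{lem}
\begin{proof}
We have $\beta_1=\psi_1\le\kappa r_1$ and $-\beta_n=\psi_{n-1}\le\kappa r_1$. If $\psi_\ell=\kappa r_\ell$, then
\[
\beta_\ell-\beta_{\ell+1}=2\psi_\ell-\psi_{\ell-1}-\psi_{\ell+1}\ge\kappa(2r_\ell-r_{\ell-1}-r_{\ell+1})=\kappa.
\]
For the last claim, differentiate $2i\psi_\ell=\tr(\Pi\log((h^*)^{-1}h))$ in a diagonalizing basis.
\end{proof}

In particular $\re h$ and $|h|$ are uniformly comparable for sectorial matrices. Since $\det|h|=1$, the function $\re\tr h$ has a positive lower bound, and it is proper on $\{\kappa\le\kappa_0\}$ for each $\kappa_0<\pi/n$.

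\subsection{Harmonic bundles}
Give $X$ its hyperbolic metric. For $x\in X$, let $z$ be a disc coordinate on $\widetilde X$ centered at $x$. It is unique up to rotation. Define the endomorphism $\mathcal H_t(h)$ by $F_h+t[\phi,\phi^h]=\mathcal H_t(h)\,dz\wedge d\bar z$ at $x$. We write
\[
D''=\db_E+\phi,\qquad D'=\partial_h+t\phi^h,
\]
and call $D'$ the \textbf{conjugate} of $D''$ with respect to $(h,t)$. This makes sense even if $\phi$ is not holomorphic. If it is, then $(D'')^2=(D')^2=0$. A \textbf{harmonic bundle} is a Higgs bundle together with a Hermitian solution of \eqref{eq:H} for $t=1$.

We use the following standard facts.
\begin{itemize}
\item[(H1)] For a stable Higgs bundle and $t>0$, there is a unique normalized Hermitian solution $h_t$, and it is smooth in $t$. Starting at any smooth normalized Hermitian metric, the flow $\dot h=-h\mathcal H_t(h)$ exists for all time and converges uniformly to $h_t$ \cite[Sections 6 and 7]{Si88}.
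\item[(H2)] The map $\NAH_t$ is continuous for $t>0$, and $\NAH_1$ is a homeomorphism. The Hitchin map is proper. The stable and irreducible loci are connected manifolds of the same dimension \cite{Si94}, \cite[Section 4]{Si97}.
\item[(H3)] Let $R$ be one plus the supremum over $X$ of the norms of the eigenvalues of $\phi$. On a harmonic bundle, $|\phi|\le CR$ with $C=C(X,n)$. This is Simpson's main estimate; see \cite[Section 2]{Mo}.
\item[(H4)] On sections of a harmonic bundle, $D'$, $D''$ and $D'D''$ have the same kernel, the \textbf{parallel} sections. We have $\|D'f\|_{L^2}\le C\|D'D''f\|_{L^2}$, and every $D'$-exact $2$-form is of the form $D'D''f$. Tensor products and $\Hom$ bundles of harmonic bundles are harmonic \cite[Sections 1 and 2]{Si92}.
\end{itemize}

\section{Solving the equation}\label{sec:exist}

\subsection{The Higgs term}
Fix a matrix $\phi$. Sectorial matrices form an open subset of $\mathrm{SL}(n,\C)$, on which we consider the holomorphic vector field
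\[
Y(h)=-h[\phi,\phi^h]=\phi^*h\phi-h\phi h^{-1}\phi^*h.
\]

\begin{lem}\label{lem:ode}
For $\tau\in\Sigma$, each trajectory of $\tau Y$ starting at a sectorial matrix exists for all positive time, and $\max\{\kappa(h),|\arg\tau|\}$ does not increase along it.
\end{lem}
\begin{proof}
We may take $\tau=e^{i\theta}$. Suppose $|\theta|<\kappa(h)<\pi/n$, and let $\ell$ be any index at which the maximum defining $\kappa(h)$ is attained. By Lemma \ref{lem:gap},
\[
\dot\psi_\ell=-\sum_{i\le\ell<j}\Big(|\phi_{ij}|^2\sin(\beta_{ij}+\theta)+|\phi_{ji}|^2\sin(\beta_{ij}-\theta)\Big)\le0,
\]
because $0<\beta_{ij}\pm\theta<n\kappa(h)<\pi$. This proves the monotonicity. It remains to exclude escape to infinity in finite time.

First let $\theta=0$. Let $v$ be a unit eigenvector for the least eigenvalue $\lambda$ of $P=\re h$. Put $p=\phi^*Pv$ and $y=h^{-1}\phi^*hv$. Then $\phi^*h^*v=2p-hy$, so
\[
\re(v^*h\phi h^{-1}\phi^*hv)=2\re(p^*y)-y^*Py\le p^*P^{-1}p\le\lambda\|\phi\|^2.
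\]
Since $\re(v^*\phi^*h\phi v)\ge0$, we get $\dot\lambda\ge-\|\phi\|^2\lambda$ in the sense of Dini derivatives. As $|h|\ge P$ and $\det|h|=1$, the trajectory is bounded on bounded time intervals.

Now let $\theta\ne0$. Let $h(r)$, $r\ge-\delta$, be the trajectory of $Y$ through the given matrix $h(0)$. Let $T(r)$ be the lifespan of the trajectory of $e^{i\theta}Y$ starting at $h(r)$. The forward flow of $Y$ is defined everywhere and preserves $e^{i\theta}Y$. Hence $T$ is non-decreasing.

Suppose $T(0)<\infty$. Then
\[
U=\{r+se^{i\theta}:-\delta<r<0,\ 0<s<T(r)\}
\]
is a Jordan domain with rectifiable boundary. The two commuting flows define a holomorphic map $H$ from $U$ to a set $\{\kappa\le\kappa_0\}$ with $\kappa_0<\pi/n$. If $T$ is continuous at $r$, then $H$ tends to infinity at the boundary point $r+T(r)e^{i\theta}$. Otherwise, local existence would give $r_j\to r$ and $c>0$ with $T(r_j)\ge T(r)+c$. So the bounded holomorphic function $1/\tr H$ tends to zero on a subset of $\partial U$ of positive length. By the uniqueness theorem of F.~and M.~Riesz \cite[Chapter 10]{Du}, it vanishes identically, which is absurd.
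\end{proof}

\subsection{The curvature term}
Let $h$ be a smooth loop of accretive matrices on the boundary of a disc centered at $0$. The Toeplitz operator $T_h$ on the Hardy space has positive real part, so it is invertible. Therefore $h$ has a Wiener--Hopf factorization $h=g_-^*g_+$, where $g_\pm$ are holomorphic in the disc, and smooth and invertible up to the boundary \cite{CG}. The extension $\widehat h=g_-^*g_+$ to the disc is independent of the factorization and satisfies $F_{\widehat h}=0$. For a constant vector $c$, one checks that
\begin{equation}\label{eq:toeplitz}
\widehat h(0)^{-1}c=(T_h^{-1}c)(0).
\end{equation}
Thus $\widehat h(0)$ is holomorphic in $h$ with respect to the uniform norm.

\begin{lem}\label{lem:WH}
If $h$ is sectorial on the circle, then $\widehat h$ is sectorial on the disc and $\max\kappa(\widehat h)=\max\kappa(h)$.
\end{lem}
\begin{proof}
For $c\ne0$ and $e=g_+^{-1}c$, the function $\widehat h(e,e)=e^*g_-^*c$ is antiholomorphic, with positive real part on the circle. Hence $\widehat h$ is accretive. The function $\log\det\widehat h$ is harmonic and vanishes on the circle, so $\widehat h$ is normalized.

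Suppose that $\kappa(\widehat h)$ has a positive maximum $\kappa$ at an interior point, with $\psi_\ell=\kappa r_\ell$ there. The proof of Lemma \ref{lem:gap} gives $\beta_\ell>\beta_{\ell+1}$. Nearby, the eigenspaces of $B$ give a smooth splitting $V\oplus W$, with $V$ of rank $\ell$, in which $\widehat h$ is block diagonal. Let $a\,d\bar z\colon W\to V$ and $b\,d\bar z\colon V\to W$ be the off-diagonal blocks of $\db$. Those of $\partial_{\widehat h}$ are $-b^{\widehat h}dz$ and $-a^{\widehat h}dz$. In a frame of $V$ that is holomorphic for the diagonal block of $\db$, the trace over $V$ of $F_{\widehat h}=0$ reads
\[
\partial_z\partial_{\bar z}\log\det(\widehat h|_V)=\tr(aa^{\widehat h})-\tr(bb^{\widehat h}).
\]
Taking imaginary parts and using \eqref{eq:trace},
\[
\partial_z\partial_{\bar z}\psi_\ell=\sum_{i\le\ell<j}(|a_{ij}|^2+|b_{ji}|^2)\sin\beta_{ij}\ge0.
\]
By the strong maximum principle, the set $\{\psi_\ell=\kappa r_\ell\}$ is open and closed in the open disc. So the value $\kappa$ is also attained on the circle.
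\end{proof}

Let $h$ be a smooth sectorial form on $E$, and let $\eps>0$ be small. For $x\in X$, restrict $h$ to the circle $|z|=\sqrt\eps$ around $x$, and let $(\mathcal P_\eps h)(x)=\widehat h(0)$. This is independent of the holomorphic frame. By \eqref{eq:toeplitz} and Lemma \ref{lem:WH}, $\mathcal P_\eps h$ is again a smooth sectorial form.

Removing the pure terms of the Taylor series of $h$ at $x$, we can write
\[
h=a(z)^*\big(1+|z|^2M+O(|z|^3)\big)b(z),\qquad M=\partial_{\bar z}(h^{-1}\partial_zh)(0),
\]
with $a,b$ holomorphic, $a(0)^*=h(0)$ and $b(0)=1$. Applying \eqref{eq:toeplitz} to the middle factor gives
\begin{equation}\label{eq:mean}
(\mathcal P_\eps h)(x)=h(0)\big(1+\eps M+O(\eps^{3/2})\big).
\end{equation}
The error is uniform when $h$ is bounded in $C^3$.

\subsection{The product formula}
For $t\in\Sigma$, define $\mathcal S_{\eps,t}h$ by first applying $\mathcal P_\eps$ and then flowing along $\eps tY$ for unit time in each fiber. Here $Y$ is formed with the coefficient of $dz$ in $\phi$. This operation preserves smooth sectorial forms and holomorphic dependence on parameters, including $t$. It does not increase $\max\{\sup_X\kappa,|\arg t|\}$. By \eqref{eq:mean},
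\begin{equation}\label{eq:consistent}
\mathcal S_{\eps,t}h=h-\eps h\mathcal H_t(h)+O(\eps^{3/2}).
\end{equation}
Write $d_\infty$ for the supremum of $d$ over $X$.

\begin{lem}\label{lem:compare}
Let $Z$ be a compact subset of the bundle of sectorial forms. There is a constant $C_Z$ such that every smooth path $h(r)$, $0\le r\le T$, of sections with values in $Z$ and with $|\dot h+h\mathcal H_t(h)|\le\eta$ satisfies
\[
\limsup_{N\to\infty}d_\infty\big(\mathcal S_{T/N,t}^Nh(0),h(T)\big)\le C_ZT\eta.
\]
\end{lem}
\begin{proof}
Put $\eps=T/N$ and $\mathcal S=\mathcal S_{\eps,t}$. Suppose that $h$ has values in $Z$, and that $h'=he^s$ with $s$ small and trace-free. The forms $he^{ws}$ are sectorial for $|w|<c_Z/\sup|s|$. The Schwarz lemma for $w\mapsto\mathcal S^j(he^{ws})(x)$ gives
\[
d_\infty(\mathcal S^jh,\mathcal S^jh')\le C_Z\sup|h-h'|\qquad\text{for all }j\ge0.
\]
By \eqref{eq:consistent}, $\mathcal Sh(j\eps)$ and $h((j+1)\eps)$ differ by at most $\eps\eta+O(\eps^{3/2})$. Apply $\mathcal S^{N-j-1}$ to both and sum over $j$.
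\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, except for sharpness]
Let $h=|h|e^{iB}$ be any smooth sectorial form. The forms $h^w=|h|e^{wB}$ are sectorial on a strip $|\im w|<1+\delta$ and Hermitian for real $w$, and $h^i=h$. For fixed $x$ and $T$, the maps
\[
(t,w)\mapsto(\mathcal S^N_{T/N,t}h^w)(x)
\]
are holomorphic with accretive values. For real $t$ and $w$, Lemma \ref{lem:compare} with $\eta=0$ shows that they converge to the heat flow at time $T$ as $N\to\infty$. By Vitali's theorem in the matrix ball, they converge locally uniformly for all $(t,w)$. Denote the limit by $\mathcal F_T(t,h^w)(x)$.

By (H1), $\mathcal F_T(t,h^w)\to h_t$ as $T\to\infty$ for real $t$ and $w$. By Vitali's theorem again, the limit exists for all $(t,w)$ and is holomorphic. It is independent of $w$ and $h$, since this is true at real points. We have thus extended $h_t(x)$ holomorphically to $t\in\Sigma$, and
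\begin{equation}\label{eq:attract}
\lim_{T\to\infty}\mathcal F_T(t,h)=h_t\quad\text{pointwise, for every smooth sectorial }h.
\end{equation}
Taking $h$ Hermitian shows that $h_t$ is normalized and that $\kappa(h_t)\le|\arg t|$. The Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
d_\infty(h_t,h_1)\le d_\Sigma(t,1),
\end{equation}
where $d_\Sigma$ is the Kobayashi distance of $\Sigma$.

\emph{Regularity.} Cut off $h_t$ in a chart and consider its Fourier coefficients $c_\nu(t)$. They are holomorphic in $t$. By \eqref{eq:schwarz} they are locally bounded, uniformly in $\nu$. On the segment $[1,2]$ they are $O(|\nu|^{-p})$ for every $p$. By the two-constants theorem, on each compact subset of $\Sigma$ they are $O(|\nu|^{-\omega p})$, where $\omega>0$ is independent of $p$. Hence $t\mapsto h_t$ is holomorphic with values in smooth forms. Equation \eqref{eq:H} holds for $t>0$, and therefore on $\Sigma$.

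\emph{Uniqueness.} If $h$ is a sectorial solution, Lemma \ref{lem:compare} for the constant path gives $\mathcal F_T(t,h)=h$. Then $h=h_t$ by \eqref{eq:attract}.

\emph{Invertibility.} The linearization has the symbol of the Laplacian, so it has index zero. Let $s$ be a trace-free element of its kernel, so that $\mathcal H_t(h_te^{ws})=O(|w|^2)$. By Lemma \ref{lem:compare}, for each fixed $T$,
\[
\mathcal F_T(t,h_te^{ws})(x)=h_t(x)\big(1+ws(x)\big)+O(|w|^2).
\]
These are holomorphic maps from a fixed disc to the accretive matrices. By \eqref{eq:attract} they tend to a constant as $T\to\infty$. So their derivatives at $0$ tend to zero, and $s=0$.
\end{proof}

\subsection{The edge of the sector}\label{sec:edge}
Let $E=\bigoplus_{j=1}^nL_j$ with $L_j=\mathcal K^{(n+1-2j)/2}$. Let $\phi_0$ be the sum of the tautological maps $L_j\to L_{j+1}\otimes\mathcal K$. This is the Fuchsian point. Take $0\ne q\in H^0(\mathcal K^n)$, viewed as a map $L_n\to L_1\otimes\mathcal K$, and set $\phi=\phi_0+q$.

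This Higgs bundle is stable. Its cyclic symmetry makes $h_t$ diagonal for $t>0$, hence for all $t$. Write $h_t=\diag(a_1,\dots,a_n)$, and put $U_j=ta_{j+1}/a_j$ for $1\le j<n$ and $U_0=U_n=t|q|^2a_1/a_n$. Equation \eqref{eq:H} becomes $\partial_z\partial_{\bar z}\log a_j=U_{j-1}-U_j$. So each integral $\int_X(U_j-U_0)$ is a topological constant, and
\[
\partial_z\partial_{\bar z}\log U_j=2U_j-U_{j-1}-U_{j+1}\quad(1\le j<n),\qquad U_0U_1\cdots U_{n-1}=t^n|q|^2.
\]
This system depends only on $t^n$. At $t^n=0$ it has the Fuchsian solution, whose linearization is invertible because the Cartan matrix is positive definite. So for small $t$ the solution is holomorphic in $t^n$, and $U_1,\dots,U_{n-1}$ are positive when $t^n$ is real.

Suppose that $h_t$ continued across the whole ray $\arg t=\pi/n$. Along it, $U_1,\dots,U_{n-1}$ would remain real and nowhere zero, hence positive, and $U_0\le0$. The integrals above would then bound $\int_X\sum_{j=0}^{n-1}|U_j|$ independently of $t$. But this sum is at least $n|t||q|^{2/n}$, a contradiction for large $|t|$. This completes the proof of Theorem \ref{thm:A}. For $n=2$, the obstruction is the one found by Uhlenbeck \cite{Uh}.

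\section{The correspondence}\label{sec:corr}

\subsection{A Chern--Weil inequality}
For a $1$-form $u=a\,d\bar z+\varphi\,dz$ with values in homomorphisms, put
\[
u^\dagger=-a^hdz+t\varphi^hd\bar z.
\]
Thus the conjugate of $D''+u$ is $D'+u^\dagger$.

Let $\theta=\arg t$ and assume $(2n-1)|\theta|<\pi$. Call an accretive form, of any rank, \textbf{narrow} if $|\arg h(v,v)|\le(n-1)|\theta|/2$ for all $v\ne0$. This property passes to subbundles and direct sums, and the forms $h_t$ have it. Norms are taken with respect to $|h|$; note that $|v|^2$ is comparable to $|h(v,v)|$.

We have $\tr(u\wedge u^\dagger)=(\tr aa^h+t\tr\varphi\varphi^h)\,dz\wedge d\bar z$. For narrow forms, expand this by \eqref{eq:trace} and multiply by $e^{-i\theta/2}$. Every term then has argument at most $(2n-1)|\theta|/2<\pi/2$ in absolute value. Therefore
\begin{equation}\label{eq:coercive}
\Big|\int_X\tr(u\wedge u^\dagger)\Big|\ge c\|u\|^2_{L^2},\qquad c=c(t,n)>0.
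\end{equation}

\begin{lem}\label{lem:CW}
Let $F$ be a bundle of rank at most $2n$ with a narrow form $H$ and an operator $D''=\db_F+\varphi$, where $\varphi$ need not be holomorphic. Let $D'$ be its conjugate, and let $V\subset F$ be a subbundle invariant under $D''+D'$. Then the second fundamental form $\mathrm{II}\in\Omega^1(\Hom(V,F/V))$ of $D''$ satisfies
\[
\|\mathrm{II}\|^2_{L^2}\le C\|(D'')^2\|_{L^1},\qquad C=C(t,n).
\]
\end{lem}
\begin{proof}
Let $W=\{w:H(v,w)=0\text{ for all }v\in V\}$, and let $\Pi$ be the projection onto $V$ along $W$. It is uniformly bounded, since $c|v|^2\le|H(v,v)|=|H(v,v+w)|\le|v||v+w|$.

Put $u=\Pi D''|_W$. The identities characterizing $\partial_H$ and $\varphi^H$, applied to $v\in V$ and $w\in W$, give $(1-\Pi)D'|_V=u^\dagger$. By invariance, $\mathrm{II}=(1-\Pi)D''|_V=-u^\dagger$. Hence
\[
\tr\big(\Pi(D'')^2\big)=d\tr(\Pi\varphi)-\tr(u\wedge u^\dagger).
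\]
Integrate and apply \eqref{eq:coercive}.
\end{proof}

\begin{cor}\label{cor:inj}
The connection $D_t$ is semisimple, and it is irreducible exactly when the Higgs bundle is stable. The map $\NAH_t$ is injective, and it is a local diffeomorphism on the stable locus.
\end{cor}
\begin{proof}
A $D_t$-invariant subbundle has degree zero, and it is $D''$-invariant by Lemma \ref{lem:CW}. So stable Higgs bundles give irreducible connections, and the first claim follows by taking direct sums. Applied to the graph of a flat isomorphism, the lemma shows that it is an isomorphism of Higgs bundles. This proves injectivity.

On the stable locus, $\NAH_t$ is smooth by Theorem \ref{thm:A}(2) and the implicit function theorem. Consider a path of solutions tangent to the kernel of its differential. After gauge transformations we may assume that $D''+D'$ is constant to first order. Put $u=\dot D''$ and $s=h^{-1}\dot h$. Then $-u=\dot D'=u^\dagger+D's$. Differentiating $(D')^2=0$ gives $D'u=0$. Since $\tr(u\wedge u)=0$, integration by parts yields
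\[
\int_X\tr(u\wedge u^\dagger)=-\int_X\tr(u\wedge D's)=0.
\]
So $u=0$ by \eqref{eq:coercive}.
\end{proof}

\subsection{Continuity and properness}
Let $R$ be as in (H3).

\begin{lem}\label{lem:growth}
Let $v\ne0$ be a $D_t$-flat section over $\widetilde X$. On each compact subset of $\widetilde X$, the oscillation of $\log|v|$ is at most $CR$. The constant is independent of $v$ and of the Higgs bundle, and is locally uniform in $t\in\Sigma$.
\end{lem}
\begin{proof}
By \eqref{eq:schwarz}, $|h_t|$ and $h_1$ are uniformly comparable. So (H3) gives $|\phi|+|\phi^{h_t}|\le CR$. Flatness means that $\partial_{h_t}v=-\phi v$ and $\db_Ev=-t\phi^{h_t}v$. Hence $f=\log h_t(v,v)$ satisfies $|\partial f|\le CR$ and $|\im f|<\pi/2$.

On a disc, the Cauchy transform writes $\bar f$ as a holomorphic function plus a term of size $O(R)$. The holomorphic function has imaginary part $O(R)$. So its oscillation on a smaller disc is $O(R)$.
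\end{proof}

\begin{prop}\label{prop:proper}
The map $\NAH_t$ is continuous and proper.
\end{prop}
\begin{proof}
By Lemma \ref{lem:growth}, the trace of the holonomy of $D_t$ along a fixed loop has modulus at most $ne^{CR}$. Along a convergent sequence in $\Dol$, these traces are therefore locally uniformly bounded holomorphic functions of $t$. For $t>0$ they converge to the trace at the limit point, by (H2). Vitali's theorem gives the same for all $t$. This proves continuity.

For properness, let $[D_t]$ range in a compact subset of $\dR$. Since the Hitchin map is proper, it suffices to bound $R$. Let $m$ be a classical harmonic metric for the semisimple connection $D_t$. Write $D_t=\nabla+\chi+\chi^m$, with $\nabla$ unitary and $\chi$ the associated Higgs field. By (H2) and (H3), $|\chi|_m\le C$. The operator
\[
D''_m=\nabla^{0,1}+\frac{1-t}{1+t}\chi^m+\frac2{1+\bar t}\chi
\]
and its conjugate with respect to $(m,t)$ add up to $D_t$. Its square is a constant multiple of $[\chi,\chi^m]$, so it is bounded with respect to $m$.

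For $r\in\R$, apply Lemma \ref{lem:CW} to the diagonal of $E\oplus E$, with the operator $D''\oplus D''_m$ and the form $h_t\oplus e^rm$. The second fundamental form is $u=D''-D''_m$. At each point choose an $|h_t|$-orthonormal basis in which $m=\diag(e^{-s_1},\dots,e^{-s_n})$, with $s_1\le\dots\le s_n$. Computing the norms on the diagonal and on the quotient, we get
\begin{equation}\label{eq:graph}
\int_X\sum_{i,j}\frac{|u_{ij}|^2}{(1+e^{s_i-r})(1+e^{r-s_j})}\le C\qquad\text{for all }r\in\R.
\end{equation}
If $i\le j$ and $|r-s_j|\le1$, the denominator is at most $(1+e)^2$. By Lemma \ref{lem:growth}, the bound on $\chi$ and the min-max principle, each $s_j$ has oscillation at most $CR$ on $X$. Integrating \eqref{eq:graph} over the $1$-neighborhood of the range of each $s_j$ gives
\[
\int_X\sum_{i\le j}|u_{ij}|^2\le CR.
\]
For $i\le j$ we also have $|\chi_{ij}|\le Ce^{(s_i-s_j)/2}\le C$. So $\phi$, which has norm at most $CR$, differs from a strictly triangular field by a term of $L^2$-norm at most $CR^{1/2}$. It follows that $\|\tr\phi^j\|_{L^2}\le CR^{j-1/2}$ for $1\le j\le n$. Since $H^0(\mathcal K^j)$ is finite dimensional, the same bounds hold for the supremum norms. Therefore $R\le CR^{1-1/(2n)}$, and $R$ is bounded.
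\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Corollary \ref{cor:inj} and Proposition \ref{prop:proper}, the image of the stable locus is open and closed in the irreducible locus, which is connected. The same argument applies in every rank at most $n$. Taking direct sums, $\NAH_t$ is surjective. A continuous proper bijection between these locally compact Hausdorff spaces is a homeomorphism.

For sharpness, take the Fuchsian point of Section \ref{sec:edge}. There $h_t=\bigoplus_jt^{(n+1)/2-j}h_1|_{L_j}$, and $D'$ is independent of $t$. Let $u_1=q\ne0$ and $u_2=q^{h_1}$. Both are annihilated by $D'$ and $D''$, so they represent independent tangent vectors to $\Dol$. We have
\[
u_1^\dagger=t^nu_2,\qquad u_2^\dagger=-t^{1-n}u_1.
\]
In a direction $u$ in their span, the variation $s=h^{-1}\dot h$ solves $D''D's=-D'u-D''u^\dagger=0$. So $s=0$, and the variation of $D_t$ is $u+u^\dagger$. For $u=u_1-t^nu_2$ this equals $(1+\bar t^{\,n}t^{1-n})u_1$, which vanishes at $t=e^{i\pi/(2n-1)}$.
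\end{proof}

\section{The conformal limit}\label{sec:CL}

In this section $(F,D'',k)$ denotes a harmonic bundle. The operator $D'$ and the symbol $\dagger$ refer to $k$ and to the coupling $1$.

\subsection{Graded models}
For $\lambda\in\C^*$ and an operator or $1$-form $P$, let $\lambda\star P$ be the result of multiplying the $(1,0)$-part of $P$ by $\lambda$. The next definition adapts the slice of Collier and Wentworth \cite{CW} to finer gradings.

\begin{defn}
A \textbf{graded model} consists of a harmonic bundle $(F,D'',k)$, an integer $N\ge1$, a self-adjoint endomorphism $A$ with constant integer eigenvalues, and $u\in\Omega^1(\End F)$, such that:
\begin{enumerate}
\item $\zeta^A(\zeta^N\star D'')\zeta^{-A}=D''$ for all $\zeta\in\C^*$;
\item $u(\zeta):=\zeta^A(\zeta^N\star u)\zeta^{-A}$ is a polynomial in $\zeta$ with $u(0)=0$;
\item $D'u=0$ and $(D''+u)^2=0$.
\end{enumerate}
Its Higgs bundle is $(F,D''+u)$, and its flat bundle is $(F,D''+u+D')$.
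\end{defn}

For the action of $\C^*$ in (1) and (2), $D''$ has weight zero, $D'$ has weight $N$, and $u$ has positive weights. We may multiply $(A,N)$ by any positive integer. So finitely many models can be given the same $N$, and direct sums of models are models.

\begin{lem}\label{lem:models}
Every stable Higgs bundle, and every flat bundle, arises from a graded model.
\end{lem}
\begin{proof}
In both cases there is a decreasing Griffiths transverse filtration by holomorphic subbundles whose associated graded Higgs bundle is semistable \cite[Theorem 2.5]{Si10}, \cite[Theorem 5.5]{La}. In this graded Higgs bundle, choose a maximal decreasing chain of graded Higgs subbundles of degree zero, with quotients indexed by $j=1,\dots,N$. Each quotient is polystable, since its socle is graded. It has a harmonic metric for which the grading is orthogonal \cite[Section 4]{Si92}.

Let $(F,D'',k)$ be the sum of these quotients, identified with the original bundle by a smooth splitting. Let $A$ act as $Np+j$ on the degree $p$ part of the $j$th quotient. The original operator is then $D''+\lambda D'+u$, where $\lambda=0$ in the Higgs case and $\lambda=1$ in the flat case. By transversality, $u$ has positive weights.

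Suppose $D'u\ne0$, and let $u_w$ be the component of lowest weight $w$ with $D'u_w\ne0$. By (H4), there is an endomorphism $f$ of weight $w$ with $D'D''f=D'u_w$. Conjugation by the unipotent automorphism $1+f$ replaces $u$ by $u-D''f$ plus terms of weight greater than $w$. After finitely many such steps, $D'u=0$. Then $(D''+u)^2=(D''+\lambda D'+u)^2=0$.
\end{proof}

\begin{lem}\label{lem:hom}
Let $F_1,F_2$ be harmonic bundles. There is $\delta>0$ with the following property. Let $u_i\in\Omega^1(\End F_i)$ satisfy $D'u_i=0$ and $\sup|u_i|<\delta$, and let $\lambda\in\C$. If $f\colon F_1\to F_2$ intertwines the operators $D''+u_i+\lambda D'$, then $D'f=0$.

Consequently, a bundle map between two graded models is a morphism of their Higgs bundles if and only if it is a morphism of their flat bundles.
\end{lem}
\begin{proof}
Apply $D'$ to $D''f+\lambda D'f+u_2f-fu_1=0$. This gives
\[
D'D''f=u_2\wedge D'f+D'f\wedge u_1.
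\]
By (H4), $\|D'f\|_{L^2}\le C\delta\|D'f\|_{L^2}$, which proves the first claim. For graded models with the same $N$, apply it to $\zeta^{A_2}f\zeta^{-A_1}$ and $u_i(\zeta)$ for small $\zeta$, with $\lambda=0$ or $\lambda=\zeta^N$. We find that morphisms of either kind commute with $D'$.
\end{proof}

\subsection{Critical points along an arc}
Let $K$ be a compact connected Lie group acting unitarily on a finite dimensional space $V$, and let $G$ be its complexification. Call $v\in V$ \textbf{stable} if no non-trivial one-parameter subgroup of $G$ has a limit on $v$. A \textbf{base change} replaces $\zeta$ by a positive power of $\zeta$. Below, $\Delta$ is a small disc around $0$ and $\Delta^*=\Delta\setminus\{0\}$.

We recall semistable reduction \cite[Lemma 5.3]{Mu}, \cite[Proposition 2.1]{Sh}. Let $v(\zeta)$ be a holomorphic germ that is non-zero and stable for $\zeta\ne0$. After a base change, there are $\gamma\in G(\C((\zeta)))$ and $e\in\mathbb Z$ such that $\zeta^{-e}\gamma v$ has a non-zero limit with closed orbit. Since $G(\C((\zeta)))=G(\C[[\zeta]])\,G(\C[\zeta^{\pm1}])$, we may take $\gamma$ holomorphic on $\C^*$.

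\begin{lem}\label{lem:arc}
Let $\Psi(\zeta,v)$ be a real-valued, real analytic, $K$-invariant function near $(0,0)\in\C\times V$. Assume that the Taylor term of $\Psi(0,\cdot)$ of bidegree $(1,1)$ is $|v|^2$. Let $v(\zeta)$ be a holomorphic germ with $v(0)=0$ that is stable for $\zeta\ne0$.

After a base change, there are a holomorphic map $\gamma\colon\Delta^*\to G$ and a real analytic map $g\colon\Delta\to G$ with $g(0)=1$, such that $\gamma v\to0$ as $\zeta\to0$, and $(g\gamma v)(\zeta)$ is a critical point of $\Psi(\zeta,\cdot)$ on its $G$-orbit.
\end{lem}
\begin{proof}
We use induction on $\dim G$, the case $\dim G=0$ being trivial. Absorbing the $G$-fixed component of $v(\zeta)$ into $\Psi$, we may assume $V^G=0$. The terms of $\Psi$ that are purely holomorphic or purely antiholomorphic in $v$ are $K$-invariant, hence $G$-invariant. We discard them. Every remaining term has positive degree in both $v$ and $\bar v$.

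By semistable reduction, after a base change $\gamma_1v=\zeta^ev_1(\zeta)$, where $p=v_1(0)\ne0$ has closed orbit. We may assume that $p$ has minimal norm in its orbit. Some homogeneous invariant of positive degree is non-zero at $p$, and it vanishes at $v(0)$, so $e\ge1$. By the previous paragraph,
\[
\Psi_1(\zeta,v)=|\zeta|^{-2e}\Psi(\zeta,\zeta^ev)
\]
is real analytic near $\{0\}\times V$, and $\Psi_1(0,v)=|v|^2$.

Let $G_1$ and $K_1$ be the identity components of the stabilizers of $p$ in $G$ and $K$. Since $p$ has minimal norm, $G_1$ is the complexification of $K_1$. Since $V^G=0$, we have $\dim G_1<\dim G$. Let $V_1=(\mathfrak gp)^\perp$. The map $(g,x)\mapsto g(p+x)$ from $G\times V_1$ to $V$ is a submersion at $(1,0)$. So $\gamma_2v_1=p+x(\zeta)$, with $\gamma_2$ and $x$ holomorphic on $\Delta$ and $x(0)=0$. For $\zeta\ne0$ the vector $x(\zeta)\in V_1$ is stable for $G_1$, because $G_1$ fixes $p$.

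Consider $\Psi_1(\zeta,\exp(s)(p+x))$ as a function of $s\in i\mathfrak k_1^\perp$, where $\mathfrak k_1^\perp$ is an invariant complement of $\mathfrak k_1$ in $\mathfrak k$. For $(\zeta,x)=(0,0)$ it has a non-degenerate minimum at $s=0$. The implicit function theorem gives a real analytic critical point $s(\zeta,x)$. The critical value $\Psi_2(\zeta,x)$ is $K_1$-invariant. For $\zeta=0$, the differential at $s=0$ is $s\mapsto2\langle sx,x\rangle$. Hence
\[
s(0,x)=O(|x|^2),\qquad\Psi_2(0,x)=|p+x|^2+O(|x|^4).
\]
So the induction hypothesis applies to $(G_1,V_1,\Psi_2,x)$. After a further base change, it gives $G_1$-valued maps $\gamma_3$ and $g_3$ such that $y=g_3\gamma_3x$ is critical for $\Psi_2$ on its $G_1$-orbit.

The products $K\exp(i\mathfrak k_1^\perp)\exp(i\mathfrak k_1)$ parametrize a neighborhood of the identity in $G$. Therefore $\exp(s(\zeta,y))(p+y)$ is critical for $\Psi_1$ on its $G$-orbit. Multiplying by $\zeta^e$, we see that $\gamma=\gamma_3\gamma_2\gamma_1$ and $g=\exp(s(\zeta,y))g_3$ have the required properties.
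\end{proof}

We transfer this to Hitchin's equation by a finite dimensional reduction of a familiar kind; compare \cite{Sz}.

\begin{prop}\label{prop:analytic}
Consider a graded model whose Higgs bundle is stable. After a base change, there is a holomorphic family $\gamma(\zeta)$, $\zeta\in\Delta^*$, of parallel automorphisms of $F$ such that:
\begin{enumerate}
\item $\widetilde u(\zeta)=\gamma u(\zeta)\gamma^{-1}$ extends holomorphically to $\Delta$, with $\widetilde u(0)=0$;
\item the Higgs bundles $D''+\widetilde u(\zeta)$ have harmonic metrics $k_\zeta$ that are real analytic in $\zeta\in\Delta$, with $k_0=k$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $G$ be the identity component of the group of parallel automorphisms of determinant one, and let $K$ be its unitary subgroup. Let $V$ be the span of the $G$-conjugates of the coefficients of $u(\zeta)$. It is finite dimensional and $D'V=0$. We give it the norm $\|v\|^2=i\int_X\tr(v\wedge v^\dagger)$.

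For $\zeta\ne0$ the vector $u(\zeta)$ is stable. Indeed, a non-trivial one-parameter subgroup with a limit would give a proper parallel subbundle preserved by $u(\zeta)$. It would have degree zero, contradicting the stability of $D''+u(\zeta)$.

For $v\in V$ and a Hermitian metric $h$, let $\Theta(v,h)$ be the left side of \eqref{eq:H} for the operator $D''+v$ and $t=1$. The $1$-form
\[
\dot h\mapsto i\int_X\tr\big(h^{-1}\dot h\,\Theta(v,h)\big)
\]
on the space of metrics is exact. A primitive is Donaldson's functional plus the squared $L^2$-norm of the Higgs field, whether or not that field is holomorphic \cite[Section 5]{Si88}. Let $\mathcal M(v,h)$ be the primitive with $\mathcal M(v,k)=\|v\|^2$.

Since $D'v=0$, we have $\Theta(v,k)=[v,v^\dagger]$. The analogous formula holds at each metric $g^*k$ with $g\in G$. Along these metrics, the $1$-form is therefore the differential of the squared norm of $v$. So $\mathcal M(v,g^*k)=\|gvg^{-1}\|^2$, and it follows that
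\begin{equation}\label{eq:invariance}
\mathcal M(gvg^{-1},h)=\mathcal M(v,g^*h)\qquad\text{for all }g\in G\text{ and all }h.
\end{equation}

Restrict $s\mapsto\mathcal M(v,ke^s)$ to self-adjoint $s$ that are orthogonal to the parallel endomorphisms. By (H4) and the analytic implicit function theorem, for small $v$ it has a unique small critical point $s(v)$. This point is real analytic in $v$, and $s(v)=O(\|v\|^2)$. The critical value $\Psi(v)$ is $K$-invariant and equals $\|v\|^2+O(\|v\|^4)$.

Suppose that a small $v$ is critical for $\Psi$ on its $G$-orbit. At $h=ke^{s(v)}$, the differential of $\mathcal M(v,\cdot)$ vanishes in the $s$-directions by construction. It vanishes in the $G$-directions by \eqref{eq:invariance}, and along constant rescalings because the degree is zero. These directions span all variations of $h$, so $\Theta(v,h)=0$.

Now apply Lemma \ref{lem:arc} to $\Psi$ and $u(\zeta)$, and put $k_\zeta=g^*\big(k\exp s(g\widetilde ug^{-1})\big)$.
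\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:C}]
First let $(E,\db_E,\phi)$ be stable. By Lemma \ref{lem:models}, write $\db_E+\phi=D''+u$ for a graded model. Apply Proposition \ref{prop:analytic}, absorbing the base change into $(A,N)$. With $\Gamma(\zeta)=\gamma(\zeta)\zeta^A$, we have
\[
D''+\widetilde u(\zeta)=\Gamma(\db_E+\zeta^N\phi)\Gamma^{-1}.
\]
Write $k_\zeta=k\,\sigma(\zeta,\bar\zeta)$, where $\sigma(\zeta,\eta)$ is holomorphic on $\Delta\times\Delta$ and $\sigma(0,0)=1$. Put
\[
D'(\zeta,\eta)=\sigma(\zeta,\eta)^{-1}\big(D'+\widetilde u(\bar\eta)^\dagger\big)\sigma(\zeta,\eta).
\]
This is holomorphic in $(\zeta,\eta)$. For $\eta=\bar\zeta$ it is the conjugate of $D''+\widetilde u(\zeta)$ with respect to $k_\zeta$. So the anticommutation relation
\begin{equation}\label{eq:anti}
[D''+\widetilde u(\zeta),D'(\zeta,\eta)]=0
\end{equation}
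holds for $\eta=\bar\zeta$, and hence on $\Delta\times\Delta$. This is an elliptic equation for $\sigma$, so $\sigma$ is holomorphic with values in $C^\infty$.

Let $P(\zeta,\eta)$ be obtained from $\Gamma(\zeta)^{-1}D'(\zeta,\eta)\Gamma(\zeta)$ by multiplying its $(0,1)$-part by $\zeta^N$. It is holomorphic on $\Delta^*\times\Delta$. The metric $\Gamma^*k_\zeta$ is harmonic for $(E,\db_E,\zeta^N\phi)$, so it is a constant multiple of $h_t$ with $t=|\zeta|^{2N}$. Therefore
\[
P(\zeta,\bar\zeta)=\partial_{h_t}+t\phi^{h_t}.
\]
The right side is invariant under rotation of $\zeta$. So the Laurent series of $P$ contains only powers of $\zeta\eta$. These powers are non-negative, because $P$ is holomorphic at $\eta=0$. Thus
\[
\partial_{h_t}+t\phi^{h_t}=\sum_{j\ge0}P_jt^{j/N},\qquad P_0=P(\zeta,0).
\]

To identify $P_0$, put $f=\sigma(\zeta,0)$, so that $D'(\zeta,0)=f^{-1}D'f$. Define $u_2$ by $D''+u_2=f(D''+\widetilde u(\zeta))f^{-1}$. By \eqref{eq:anti}, $D'u_2=0$. Both $u_2$ and $\widetilde u(\zeta)$ tend to zero with $\zeta$, so Lemma \ref{lem:hom} gives $D'f=0$ for small $\zeta$. Hence $D'(\zeta,0)=D'$. Since $\gamma$ is parallel and $D'$ has weight $N$, we get $P_0=D'$. In other words,
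\[
D_0=D''+u+D'
\]
is the flat connection of the graded model. Taking direct sums, the expansion and this description of $D_0$ hold for all polystable Higgs bundles.

By Lemma \ref{lem:hom}, the assignment $(E,\db_E,\phi)\mapsto(E,D_0)$ is a fully faithful functor. It respects tensor products, because $D_t$ does for $t>0$. It remains to match the simple objects.

Let $E$ be stable, and let $V\ne0$ be a $D_0$-invariant subbundle. The flat bundle $V$ has a graded model. By Lemma \ref{lem:hom}, its inclusion is a morphism of Higgs bundles. So $V$ is a Higgs subbundle of degree zero, and $V=E$. Thus $D_0$ is irreducible.

Conversely, take an irreducible flat bundle and a graded model for it. The Higgs bundle of the model is semistable, because $u(\zeta)\to0$, and semistability is open and invariant under scaling the Higgs field. So it contains a stable Higgs subbundle $E$ of degree zero. By Lemma \ref{lem:hom}, the inclusion of $(E,D_0)$ is flat. By irreducibility it is an isomorphism.
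\end{proof}

\end{document}
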